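\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{teo}{Theorem}[section]
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Frob}{{\rm Frob}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Nrd}{{\rm Nrd}}
\newcommand{\CT}{{\rm CT}}
\newcommand{\Ad}{{\rm Ad}}
\begin{document}
\title{{\bf Generic Frobenius elements in extensions of $\Q$ unramified outside one prime}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We study the mod $p$ Galois representations attached to Hilbert cuspforms of parallel weight $2$ and $p$-power level over the layers of the cyclotomic $\Z_p$-extension of $\Q$. Using the trace formula modulo $p$, we show that their traces of Frobenius at any finite set of primes with distinct residue characteristics, different from $p$, are Zariski dense. As a consequence, in the Galois group of the maximal extension of $\Q$ unramified outside $p$, the decomposition group at every prime $q\neq p$ has infinite prime-to-$p$ part, even modulo the prosolvable radical.
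\end{abstract}

\section{The result and its proof}

Let $\Pi$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. Gross conjectured that $\Pi$ is never prosolvable. Classical cuspforms of level $1$ show this for $p\geq 11$. The primes $2,3,5$ were settled with Hilbert modular forms over small layers of the cyclotomic $\Z_p$-extension ([De], [DGV]), and Dieulefait settled $p=7$ with a Siegel cuspform [Di]. These proofs start from a particular form and compute a few Frobenius elements, which turn out to be generic enough to force a large image. Here we go in the opposite direction. We fix the primes first, and prove without machine computation that there are forms whose Frobenius elements at these primes are as generic as we wish.

This bears on a basic question about $\Pi$. Decomposition groups in Galois groups with restricted ramification are expected to be as large as the restriction allows (see the introduction of [CC]). Chenevier and Clozel ([Ch], [CC]) proved this at the primes where ramification is allowed, provided that there are at least two of them. For $\Pi$ and a prime $q\neq p$, the expected decomposition group is $\hat\Z$. The cyclotomic character supplies a factor $\Z_p$. But a $p$-adic representation has virtually pro-$p$ image, so no finite set of modular forms can add more than a finite group to this. We prove, for every odd $p$ and every $q\neq p$, that the prime-to-$p$ part is infinite. This falls short of the full expectation: we do not show that the group is $\hat\Z$, and we treat neither $q=p$ nor $p=2$.

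The density statement is a mod $p$ counterpart of the equidistribution of Hecke eigenvalues [Se2]. There one term of the trace formula dominates the others. Modulo $p$ no term dominates, and most terms involve class numbers that we cannot control. We separate the terms with Hecke operators at auxiliary primes whose norms are very small compared with the discriminant of the base field. These operators introduce no ramification, and we will see that they introduce no new terms either.\\

Let us fix the setup. From now on $p$ is odd, $\Q_\infty=\bigcup\Q_r$ is the cyclotomic $\Z_p$-extension, and
$$F=\Q_r,\qquad d=[F:\Q]=p^r,\qquad \Gamma=\Gal(F/\Q).$$
The word ``bounded'' always means bounded independently of $r$. The unique prime $\gp$ of $F$ above $p$ has residue field $\F_p$. A rational prime $q\neq p$ has boundedly many primes $v$ above it, and their norms satisfy $Nv\equiv q \pmod p$. We use two facts on class numbers.

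(1) (Iwasawa; [Wa2], Theorem 10.4.) If $K$ is imaginary quadratic, $p$ does not split in $K$ and $p\nmid h(K)$, then $p\nmid h(KF)$.

(2) The $2$-part of the narrow class number $h^+(F)$ is bounded. Indeed, $h^+(F)$ divides the class number of $\Q(\mu_{pd})$, because this field is totally ramified over $F$ at $\gp$, and the $2$-part of that class number is bounded by Washington's theorem [Wa1].

Let $B_0$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. Put $B=B_0\otimes F$, and let $G$ be the algebraic group $B^\times/F^\times$. As $d$ is odd, $B$ is ramified exactly at $\gp$ and the real places. For $v\neq\gp$, a maximal order of $B_0$ defines a subgroup $U_v\cong\PGL(2,\mathcal O_v)$ of $G(F_v)$. Let $U_\gp$ be the image of the principal units of $B_\gp$. It is normal in $G(F_\gp)$, and the quotient $\Delta$ is dihedral of order $2(p+1)$. Put $U=\prod U_v$, and let $M$ be the space of $\bar\Q_p$-valued functions on the finite set $G(F)\backslash G(\A_{F,f})/U$. The Hecke operators $T_v$, for $v\ne\gp$, act on $M$ and commute with the action of $\Delta$. All these operators preserve the $\Z$-valued functions.

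A system of eigenvalues $(a_v)$ in $M$ either satisfies $a_v=\pm(Nv+1)$ for all $v$, or comes from a Hilbert cuspform of parallel weight $2$, trivial central character and level a power of $\gp$ [JL]. In the second case there is a semisimple representation $\bar\rho:\Gal(\bar\Q/F)\to\GL(2,\bar\F_p)$, unramified outside $p$, such that $\bar\rho(\Frob\,v)$ has trace $\bar a_v$ and determinant $Nv$ [Ca].

For $\gamma\in G(F)$, $\gamma\neq1$, let $L_\gamma=F(\gamma)$, a totally imaginary quadratic extension of $F$, and let
$$t(\gamma)={\rm Trd}(\gamma)^2/\Nrd(\gamma)=2+\gamma/\bar\gamma+\bar\gamma/\gamma .$$
All conjugates of $t(\gamma)$ lie in $[0,4)$, and $t(\gamma)$ is integral at every prime that does not split in $L_\gamma$, in particular at $\gp$. By Skolem--Noether, the conjugacy class of $\gamma$ is determined by $t(\gamma)$ if $t(\gamma)\neq0$, and by $\Nrd(\gamma)\in F^\times/F^{\times2}$ if $t(\gamma)=0$.

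Let $\Omega\neq\{1\}$ be a conjugacy class of $\Delta$, and let $R$ be the sum of its elements. Let $\varphi$ be a polynomial in the $T_v$ with coefficients in $\Z[1/2]$. The trace formula for a compact quotient gives
$$\Tr(R\varphi\mid M)=\sum_{\gamma}W(\gamma,\varphi),\qquad W(\gamma,\varphi)=c(\gamma)\,O(\gamma,\varphi),\eqno(3)$$
where $\gamma$ runs over the non-trivial conjugacy classes of $G(F)$. The identity does not contribute because $1\notin\Omega$. To describe the two factors, write $L=L_\gamma$ and give volume $1$ to each $U_v$ and each $\mathcal O_{L,v}^\times/\mathcal O_v^\times$.

We have $c(\gamma)=0$ unless the image of $\gamma$ in $\Delta$ lies in $\Omega$, and in that case
$$c(\gamma)=\frac{|\Delta|}{\iota\, e}\cdot\frac{|{\rm Cl}(L)/{\rm im}\,{\rm Cl}(F)|}{|Z|}.\eqno(4)$$
Here $\iota\le2$ is the index of $L^\times/F^\times$ in the centralizer of $\gamma$, $e\le 2$ is the ramification index of $\gp$ in $L$, and $Z$ is the finite subgroup of $L^\times/F^\times$ consisting of the elements that lie in every $\mathcal O_{L,v}^\times/\mathcal O_v^\times$. The map $x\mapsto x/\bar x$ embeds $Z$ in the roots of unity of $L$.

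The orbital integral $O(\gamma,\varphi)$ is linear in $\varphi$, and for $\varphi=\prod\varphi_v$ it is a product of local factors $O_v(\gamma,\varphi_v)\in\Z[1/2]$ over $v\neq\gp$. View $\varphi_v$ as a function of the distance on the tree of $\PGL(2,F_v)$. Then $O_v(\gamma,\varphi_v)$ is the sum of $\varphi_v({\rm dist}(x,\gamma x))$ over the vertices $x$ if $v$ is inert in $L$, and half of this sum if $v$ is ramified. If $v$ splits, it is the same sum taken modulo a translation of length one in $L_v^\times/F_v^\times$. We need three standard properties.

(5) If $\gamma$ moves some vertex by a distance $n$, then $v(t(\gamma))\geq-n$ and $v(\Nrd\,\gamma)\equiv n \pmod 2$.

(6) Suppose that $v(\Nrd\,\gamma)$ is even and $t(\gamma)-4$ is a unit at $v$. Then $v$ is split or inert in $L$, and the fixed set of $\gamma$ is a line or a vertex, respectively. Thus $O_v(\gamma,1)=1$. The operator $S_v=T_v^2-Nv-1$ is the characteristic function of distance $2$, so $O_v(\gamma,S_v)$ is $Nv-1$ in the split case and $Nv+1$ in the inert case.

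(7) For a polynomial $\varphi$ in the $T_v^2$, let $\CT(\varphi)$ be its constant term after the Satake substitution $T_v^2=Nv\,(y_v+2+y_v^{-1})$. If $v$ splits in $L$ and $\gamma$ is represented by a unit generating the local order of conductor $v^m$, then $O_v(\gamma,\varphi_v)=(Nv)^m\,\CT(\varphi_v)$ for every polynomial $\varphi_v$ in $T_v^2$.\\

Now fix distinct primes $q_1,\dots,q_s\neq p$, with $s\ge1$, a prime $\gq_i$ of $\Q_\infty$ above each $q_i$, and a non-zero polynomial $P\in\bar\F_p[x_1,\dots,x_s]$. We also write $\gq_i$ for the prime of $F$ below $\gq_i$. We will show that:\\
(a) there are few cyclotomic integers with bounded conjugates, and a cyclotomic number with bounded conjugates cannot have a small non-trivial denominator;\\
(b) there are infinitely many imaginary quadratic fields to which (1) applies and in which all the $q_i$ split;\\
(c) such a field gives a term of (3) that is a $p$-adic unit, for a suitable multiple of $P$;\\
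(d) for large $r$, some cuspform has $P(\bar a_{\gq_1},\dots,\bar a_{\gq_s})\neq0$;\\
(e) this cuspform can be chosen with large residual image.\\

(a) Let $n=pd$, let $\zeta$ be a primitive $n$-th root of unity, and put $E=\Q(\zeta)\supset F$. Let $H\geq1$ be an integer. We claim the following; compare [Lo], [Ko] and [AD] for results of the same kind.

{\it (i) At most $(2n+1)^{p^2H^2}$ integers of $E$ have all their conjugates bounded by $H$ in absolute value.}

{\it (ii) Let $l\ge2$ be an integer with $8p^2H^2l^5<n$. Suppose that all conjugates of $x\in E$ are bounded by $H$, and that $\ga x\subset\mathcal O_E$ for an ideal $\ga$ of $\mathcal O_E$ prime to $p$ with $N\ga<2^l$. Then $x$ is integral.}

For $i\in\Z/n$ put $u_i=\Tr_{E/\Q}(x\zeta^{-i})/d$. The trace of a power of $\zeta$ is $0$, $-d$ or $(p-1)d$, so the $u_i$ are integers when $x$ is integral. Orthogonality of characters gives
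$$\sum_i u_i\zeta^i=px,\qquad \sum_i u_i^2=\frac{n}{d^2}\sum_{\sigma\in\Gal(E/\Q)}|\sigma x|^2\leq p^2H^2 .$$
An integral vector satisfying this bound is a sum of at most $p^2H^2$ signed basis vectors. This proves (i).

For (ii), let $b_i\in[-1/2,1/2]$ be the difference between $u_i$ and a nearest integer, so that $|b_i|\leq|u_i|$. Take any $k_1,\dots,k_l\in\Z/n$. Two of the $2^l$ subset sums of the $\zeta^{k_j}$ are congruent modulo $\ga$. Hence there are $\epsilon_j\in\{0,\pm1\}$, not all zero, with $z=\sum\epsilon_j\zeta^{k_j}\in\ga$. Since $zx$ is integral,
$$\sum_j\epsilon_jb_{i-k_j}\in\Z\quad\hbox{for all } i.\eqno(8)$$

Suppose that some $|b_i|\geq1/l$. After multiplying $x$ by a power of $\zeta$, we may assume that $i=0$. The set $Y$ of indices with $|b_i|\geq1/(2l^2)$ has at most $4p^2H^2l^4$ elements. As $2l|Y|<n$, we can choose $k_1,\dots,k_l$ successively so that $k_j-k_{j'}\notin Y$ for $j\neq j'$. Take $i=k_j$ in (8), for some $j$ with $\epsilon_j\neq0$. The sum differs from $\pm b_0$ by less than $1/(2l)$, so it is not an integer, a contradiction.

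Thus all $|b_i|<1/l$. Now take $k_j=j$. All the sums (8) vanish, so $z\sum b_i\zeta^i=0$. We have $z\neq0$ because $l\leq[E:\Q]$. Therefore $px=\sum(u_i-b_i)\zeta^i$ is integral. Since $\ga$ is prime to $p$, so is $x$.\\

(b) {\it Let $S$ be a finite set of primes different from $p$. There are infinitely many imaginary quadratic fields $K$ such that every prime of $S$ splits in $K$, $p$ does not split in $K$, and $p\nmid h(K)$. If $p=3$, we can take $3$ inert in $K$.}

For $p=3$ this follows from the Davenport--Heilbronn theorem in arithmetic progressions [NH]: at least half of the imaginary quadratic fields with given unramified behaviour at finitely many primes have class number prime to $3$.

Let $p\geq5$. The closest results we know, [Wi2] and [BRR], either restrict the primes of $S$ modulo $p$ or leave the behaviour at $p$ unspecified, so we give a proof. The use of the trace formula for this purpose goes back to Hartung [Ha]. It is enough to find one field for every $S$, since finitely many given fields can be excluded by adding to $S$ an inert prime for each. We may assume that $2,3\in S$.

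First choose a semistable elliptic curve over $\Q$ which has good reduction and $a_q=1$ at every $q\in S$, and whose discriminant is exactly divisible by $p$. To do so, take a Weierstrass equation congruent modulo each $q\in S$ to that of a curve with $q$ points, which exists by Deuring's theorem, and congruent modulo $p^2$ to $y^2+xy=x^3+p$. The invariant $c_4$ is non-zero and does not involve the constant coefficient of the equation. The discriminant is quadratic in that coefficient, with leading coefficient $-432$. So we can adjust the constant coefficient until $c_4$ and the discriminant are coprime.

Let $\bar\tau$ be the representation on the $p$-torsion of this curve. If it were reducible, semistability would give $a_q\equiv1+q\pmod p$ ([Se1], \S5.4), which is false. Its image has order divisible by $p$, by the condition on the discriminant, and its determinant is surjective. So the image is $\GL(2,p)$.

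Next, there is a squarefree $N$, divisible by $p$ and prime to $S$, such that {\it exactly one} newform of weight $2$ on $\Gamma_0(N)$, with coefficients in $\bar\Q_p$, has residual representation $\bar\tau$. This is the method of Ramakrishna [Ra] as used by Khare [Kh] (see also [Ta], \S1), and we recall the argument. Start with $N$ equal to the product of the primes where $\bar\tau$ ramifies. Consider deformations with determinant the cyclotomic character $\chi$, unramified outside $N$, which at each $\ell\mid N$ have the form $\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$ up to an unramified twist of order at most $2$. These local conditions are unobstructed. Their tangent spaces have dimension $h^0(\Q_\ell,\Ad^0)$ for $\ell\neq p$ and $h^0(\Q_p,\Ad^0)+1$ for $\ell=p$. Hence the Selmer group and the dual Selmer group have the same dimension.

Suppose that they contain non-zero classes $\xi$ and $\xi'$. The modules $\Ad^0$ and $\Ad^0(1)$ are simple and non-isomorphic, and $H^1(\GL(2,p),\cdot)$ vanishes on both, also for $p=5$. By Chebotarev, there is a prime $\ell\notin S$, $\ell\nmid N$, at which $\xi$ and $\xi'$ are non-zero and $\bar\tau(\Frob\,\ell)$ has eigenvalues $2,1$. The tangent space of our condition at $\ell$ is a line complementary to the unramified line. So replacing $N$ by $N\ell$ lowers both dimensions by one. Eventually both groups vanish, and the deformation ring is $\Z_p$. Its unique point is modular ([Wi1], [TW]). Its level is exactly $N$: the original primes divide it because of the ramification of $\bar\tau$, and the added ones because of the Weil bound. Conversely, every newform of level $N$ lifting $\bar\tau$ gives a point of this ring. This proves the assertion.

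Define a linear form on the Hecke algebra away from $N$ by
$$\Lambda(T_m)=\Tr\big(T_m\mid S_2^{\rm new}(\Gamma_0(N))\big)-\mu(N)\sigma_1(m).$$
If $m$ is not a square, the Eichler--Selberg formula [Hi] gives, after removing oldforms,
$$\Lambda(T_m)=-\frac12\sum_{u^2<4m}\ \sum_{\mathcal O\ni\alpha}\frac{h(\mathcal O)}{[\mathcal O^\times:\pm1]}\prod_{\ell\mid N}\Big(\Big\{\frac{\mathcal O}{\ell}\Big\}-1\Big).$$
Here $\alpha$ is a root of $X^2-uX+m$, and $\mathcal O$ runs over the orders of $K=\Q(\alpha)$ containing $\alpha$. The symbol is $1$ if $\ell$ divides the conductor of $\mathcal O$, and is the Kronecker symbol of $K$ at $\ell$ otherwise. Grouping by fields, we write $\Lambda(T_m)=\sum_Kh(K)\Lambda_K(T_m)$ with $\Lambda_K(T_m)\in\Z[1/6]$. If $p$ splits in $K$, then $\Lambda_K=0$.

Suppose that $q\in S$ does not split in $K$ and that $m$ is prime to $qN$. Then
$$\Lambda_K(T_{q^3m})=(q+1)\Lambda_K(T_{qm}).$$
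Indeed, both sides vanish if $q$ is inert. If $q$ is ramified, $\alpha\mapsto q\alpha$ is a bijection between the integers of norm $qm$ and those of norm $q^3m$, and $\Z[\alpha]$ has conductor prime to $q$. The orders containing $q\alpha$ are then the orders containing $\alpha$ and their suborders of index $q$, and the latter contribute $q$ times as much as the former.

Let $T'$ be an integral polynomial in the Hecke operators away from $N$ and $S$ whose eigenvalue, modulo the maximal ideal of $\bar\Z_p$, is $1$ on our unique newform and $0$ on the other newforms of level $N$ and on the system $\sigma_1$. It exists because the residual system of $\bar\tau$ has values in $\F_p$ and differs from each of the others at infinitely many primes. Put
$$T=T'\prod_{q\in S}\big(T_{q^3}-(q+1)T_q\big).$$
When $a_q=1$ we have $a_{q^3}-(q+1)a_q=-3q$. Hence $\Lambda(T)\equiv\prod_{q\in S}(-3q)\not\equiv0\pmod p$. The operator $T$ is an integral combination of operators $T_m$ with $m$ not a square, so $h(K)\Lambda_K(T)\not\equiv0\pmod p$ for some $K$. By the two vanishing properties above, this $K$ is as required.\\

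(c) We may replace $P$ by any non-zero multiple. Multiply it by $x_1^2-(q_1+1)^2$, and then take the product of all its transforms under sign changes of the variables and Galois conjugation. Now $P\in\F_p[x_1^2,\dots,x_s^2]$. The substitution $x_i^2=q_i(y_i+2+y_i^{-1})$ turns $P$ into a non-zero Laurent polynomial, invariant under each $y_i\mapsto y_i^{-1}$. If the monomial $\prod y_i^{m_i}$ occurs in it, multiply by $\prod(y_i^{m_i}+y_i^{-m_i})$, which is a polynomial in the $x_i^2$. The constant term becomes $2^s$ times the coefficient of that monomial. So we may assume that the constant term $c_0\in\F_p$ of $P$ is non-zero. Lift $P$ to $\tilde P\in\Z[x_1^2,\dots,x_s^2]$.

Choose $j$ such that all primes above the $q_i$ are inert in $\Q_\infty/\Q_j$. For $r\geq j$ put
$$f_0=\prod_{\sigma\in\Gal(\Q_j/\Q)}\tilde P(T_{\sigma\gq_1},\dots,T_{\sigma\gq_s}).$$
This polynomial is $\Gamma$-invariant, and
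$$\CT(f_0)\equiv c_0^{\,p^j}\not\equiv0\pmod p.\eqno(9)$$
To see this, expand the product by choosing a Laurent monomial in each factor. The $p$-group $\Gal(\Q_j/\Q)$ permutes the choices that contribute to the constant term, and preserves their contributions. A fixed choice uses the same exponents $(m_1,\dots,m_s)$ in every factor. As the $q_i$ are distinct, it contributes only if all $m_i=0$.

Let $A_0=(q_1\cdots q_s)^{p^j\deg\tilde P}$. By (b), applied with $S=\{q_1,\dots,q_s\}$, we can choose $K=\Q(\sqrt{-D})$, with $D$ squarefree, such that moreover
$$K\neq\Q\big(\sqrt{t(t-4)}\big)\quad\hbox{for all } t\in A_0^{-1}\Z \hbox{ with } 0<t<4.\eqno(10)$$
The field $K$ does not depend on $r$. Since $p$ does not split in it, it embeds in $B_0$. Let $\gamma_0\in G(F)$ be the image of $\sqrt{-D}$, and let $\Omega$ be the conjugacy class of its image in $\Delta$. This class is not trivial, because $\sqrt{-D}$ either has odd valuation in $B_\gp$ or is a unit with residue outside $\F_p$. Finally, put
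$$f=f_0\prod_{v\mid D,\ v\neq\gp}T_v .$$
The group $\Gamma$ acts on $B_0\otimes F$ and preserves $U$, $\Omega$ and $f$. Therefore
$$W(\sigma\gamma,f)=W(\gamma,f)\quad\hbox{for all }\sigma\in\Gamma.\eqno(11)$$

With this choice of $\Omega$, {\it all the terms of (3) are $p$-integral}. By (4) we only have to check that $\mu_p\not\subset L_\gamma$ when $c(\gamma)\neq0$. For $p\geq5$ this holds because $[F(\mu_p):F]=p-1>2$. For $p=3$ we took $3$ inert in $K$. An element mapping to $\Omega$ is then represented by a unit of $B_\gp$ with residue outside $\F_3$. So $\gp$ is inert in $L_\gamma$, whereas it ramifies in $F(\mu_3)$.

Moreover, {\it $W(\gamma_0,f)$ is a $p$-adic unit}. The factor $c(\gamma_0)$ is a unit by (1) and (4). The primes above the $q_i$ split in $KF$ and do not divide $D$, so together they contribute a unit, by (7) and (9). The remaining primes $v\neq\gp$ are of three kinds.
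\begin{itemize}
\item If $v\nmid2D$, the factor is $1$ by (6).
\item If $v\mid D$, then $v$ ramifies in $KF$ and $\gamma_0$ inverts an edge. Only the two ends of this edge are moved by distance $1$, so the factor is $1$.
\item If $v\mid2$ and $D\equiv1\pmod4$, then $\gamma_0$ is a unit generating the maximal order of a ramified extension. It fixes two vertices, and the factor is $1$. If $v\mid 2$ and $D\equiv3\pmod4$, then $\gamma_0$ generates the order of conductor $v$. The factor is $Nv\equiv2$ or $Nv+2\equiv4\pmod p$, according as $v$ is split or inert.
\end{itemize}

(d) Put $A=A_0D$. Let $\Sigma$ be the set of non-trivial conjugacy classes $\gamma$ such that $At(\gamma)$ is integral and $v(\Nrd\,\gamma)$ is even for all $v\nmid pA$. It is stable under $\Gamma$. We claim that there is a constant $C$, independent of $r$, such that for $r\geq1$
$$|\Sigma|\leq d^{\,C}.\eqno(12)$$
The classes with $t(\gamma)\neq0$ are counted by (a)(i), with $H=4A$. Those with $t(\gamma)=0$ are determined by the totally positive element $\Nrd\,\gamma$ modulo squares, which can have odd valuation only at a bounded set of primes. So it suffices to bound the group of totally positive elements with all valuations even, modulo squares. This group maps to ${\rm Cl}(F)[2]$. The kernel is the group of totally positive units modulo squares, of order $h^+(F)/h(F)$. Both are bounded by (2), and (12) follows.

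Next we look at the classes in $\Sigma$ that are fixed by $\Gamma$. If such a class has $t=t(\gamma)\neq0$, then $t\in A^{-1}\Z$, $0<t<4$, and $L_\gamma=F(\sqrt{t(t-4)})$. If $t=0$, then $\Nrd\,\gamma$ is congruent modulo squares to its norm to $\Q$, because $d$ is odd. In that case $L_\gamma=F(\sqrt{-\nu})$ for a positive divisor $\nu$ of $pA$. Thus there is a finite set $\mathcal K$ of imaginary quadratic fields, independent of $r$, such that every fixed class has $L_\gamma=K'F$ for some $K'\in\mathcal K$.

{\it The only fixed class with $L_\gamma=KF$ and $W(\gamma,f)\neq0$ is $\gamma_0$.} Indeed, if $t=0$, then $\gamma$ is conjugate to $\gamma_0$. If $t\neq0$, then $t$ is rational and $K=\Q(\sqrt{t(t-4)})$. Now $t$ is integral at the primes dividing $pD$, because they do not split in $KF$. At the other primes, (5) shows that $A_0t$ is integral. This contradicts (10).

We now choose the auxiliary primes. Call a rational prime {\it bad} if it divides $2pA$, or divides the norm from $F$ to $\Q$ of $A(t(\gamma)-4)$ for some $\gamma\in\Sigma$. These norms are non-zero integers of absolute value at most $(4A)^d$. By (12), there are $O(d^{\,C+1})$ bad primes.

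Let $K'\in\mathcal K$, $K'\neq K$. As $d$ is odd, $F$ and $KK'$ are linearly disjoint. So there is an invertible residue class, to a modulus of size $O(d)$, whose primes split completely in $F$ and split in exactly one of $K$ and $K'$. Put $X=\exp(d^{1/10})$. The modulus is $O((\log X)^{10})$, so by the Siegel--Walfisz theorem this class contains $\gg X/(d\log X)$ primes up to $X$. For large $r$ we can therefore choose one of them, $\ell_{K'}$, which is not bad. Let $I$ be the set of all primes of $F$ above the $\ell_{K'}$. It is stable under $\Gamma$, and (6) applies to every $\gamma\in\Sigma$ at every $v\in I$.

Attach to $\gamma\in\Sigma$ its {\it pattern} $\varepsilon(\gamma)\in\{0,1\}^I$, whose $v$-th coordinate is $0$ if $v$ splits in $L_\gamma$ and $1$ if $v$ is inert. Define $w:\{0,1\}^I\to\F_p$ by
$$w(\varepsilon)=\sum_{\gamma\in\Sigma,\ \varepsilon(\gamma)=\varepsilon}W(\gamma,f)\bmod p .$$

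{\it The function $w$ is not identically zero.} To see this we count fixed points of the $p$-group $\Gamma$, as in the applications of Smith theory to base change [TV]. The pattern $\varepsilon(\gamma_0)$ is $\Gamma$-invariant, so $\Gamma$ permutes the classes with this pattern. By (11) and $p$-integrality, only the fixed classes contribute to $w(\varepsilon(\gamma_0))$. By the choice of the $\ell_{K'}$, a fixed class with this pattern has $L_\gamma=KF$. Hence $w(\varepsilon(\gamma_0))$ is the reduction of $W(\gamma_0,f)$, which is non-zero by (c).

The support of $w$ is thus non-empty, and it has at most $d^{\,C}$ points. We apply the usual halving argument to it. As long as more than one point remains, choose a coordinate that is not constant on the remaining points, and keep the points with the less frequent value, breaking ties arbitrarily. We end with a point $\eta$ and a set $J\subset I$, with $|J|\leq C\log_2d$, such that $\eta$ is the only point of the support that agrees with $\eta$ on $J$. The point $\eta$ need not be $\varepsilon(\gamma_0)$. Put
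$$g=\prod_{v\in J,\ \eta_v=1}\frac{S_v-Nv+1}{2}\ \prod_{v\in J,\ \eta_v=0}\frac{Nv+1-S_v}{2}.$$
For $\gamma\in\Sigma$, property (6) shows that $W(\gamma,fg)=W(\gamma,f)$ if $\varepsilon(\gamma)$ agrees with $\eta$ on $J$, and that $W(\gamma,fg)=0$ otherwise.

It remains to see that $g$ brings in no class outside $\Sigma$. Suppose that $W(\gamma,fg)\neq0$. By (5), $v(\Nrd\,\gamma)$ is even for all $v\nmid pA$, and $x=At(\gamma)$ satisfies $\ga x\subset\mathcal O_E$, where $\ga=\prod_{v\in J}v^2\mathcal O_E$. The conjugates of $x$ are bounded by $4A$, and
$$\log N\ga\leq2(p-1)\,|J|\log X=O(d^{1/10}\log d).$$
For large $r$, (a)(ii) applies with $H=4A$ and $l=\lfloor d^{1/6}\rfloor$. So $x$ is integral and $\gamma\in\Sigma$. The trace formula (3) now gives
$$\Tr(Rfg\mid M)\equiv w(\eta)\not\equiv0\pmod p .$$

The operators $R$ and $T_v$ commute and have integral eigenvalues. So there is a system of eigenvalues $(a_v)$ in $M$ on which $f$ takes a unit value. Since $\tilde P(T_{\gq_1},\dots,T_{\gq_s})$ is a factor of $f$, we get $P(\bar a_{\gq_1},\dots,\bar a_{\gq_s})\neq0$. We arranged that $x_1^2-(q_1+1)^2$ divides $P$, so this system comes from a cuspform.\\

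(e) Let $k_0\geq2$ be given. We apply (d) to a longer list of primes and a multiple of $P$.

A quadratic extension of $F$ unramified outside $p$ has conductor dividing $\gp\infty$. By (2), the number of such extensions is bounded. Distinct ones stay distinct and quadratic as we go up the tower, so from some layer $\Q_{r_0}$ on they all come from $\Q_{r_0}$. For each of these extensions of $\Q_{r_0}$, choose an inert prime and a prime of $\Q_\infty$ above it, always with a new residue characteristic. Add these primes $\gq_{s+1},\dots,\gq_{s'}$ to the list, and multiply $P$ by $x_{s+1}\cdots x_{s'}$. The chosen primes stay inert over every layer, since the residue degrees in the tower are odd.

Choose $j$ as in (c) for the longer list, and put
$$m=60\,(p-1)\,h(\Q_j)\prod_{1\le k<k_0}(p^{2k}-1).$$
Multiply $P$ also by $\prod\big(x_1^2-q_1(y+2+y^{-1})\big)$, where $y$ runs over the $m$-th roots of unity in $\bar\F_p$. Let $\bar\rho$ be the representation that (d) provides, and let $y$ now denote the ratio of the eigenvalues of $\bar\rho(\Frob\,\gq_1)$. Then $y^m\neq1$. We go through Dickson's classification of the finite subgroups of $\PGL(2,\bar\F_p)$.

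Suppose that $\bar\rho$ is reducible. The ratio of its two characters has order prime to $p$, so its conductor divides $\gp\infty$. As $\gq_1$ is extended from $\Q_j$, the ideal $\gq_1^{h(\Q_j)}$ is principal. The $(p-1)$-th power of a generator is totally positive and congruent to $1$ modulo $\gp$. Class field theory then gives $y^m=1$, a contradiction.

Suppose that the projective image is dihedral. Then $\bar\rho$ is induced from a quadratic extension of $F$ unramified outside $p$, and its trace vanishes at the inert primes. This contradicts $\bar a_{\gq_{s+1}}\cdots\bar a_{\gq_{s'}}\neq0$.

The groups $A_4$, $S_4$ and $A_5$ are excluded because $y^{60}\neq1$. So the projective image is $\PSL(2,p^k)$ or $\PGL(2,p^k)$ for some $k$. Then $y^{p^{2k}-1}=1$, which forces $k\geq k_0$.\\

In (e) we may replace $m$ by any multiple. So the order of $y$, which is prime to $p$, can be made as large as we like, and it divides the order of the projective image of $\Frob\,\gq_1$. This element lies in a decomposition group of $\Pi$ at $q_1$. Also, the projective image has no non-trivial solvable normal subgroup. Hence the projective representation is trivial on those elements of the prosolvable radical of $\Pi$ that fix $F$. Altogether we have proved:

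\begin{teo}
Let $p$ be an odd prime. Let $q_1,\dots,q_s$ be distinct primes different from $p$, and let $\gq_i$ be a prime of $\Q_\infty$ above $q_i$. Let $P\in\bar\F_p[x_1,\dots,x_s]$ be non-zero, and let $k_0\geq2$. Then, for every sufficiently large $r$, there is a Hilbert cuspform over $\Q_r$, of parallel weight $2$, trivial central character and level a power of $\gp$, whose mod $p$ representation $\bar\rho$ is unramified outside $p$, satisfies
$$P\big(\Tr\,\bar\rho(\Frob\,\gq_1),\dots,\Tr\,\bar\rho(\Frob\,\gq_s)\big)\neq0,$$
and has projective image $\PSL(2,p^k)$ or $\PGL(2,p^k)$ with $k\geq k_0$.

In particular, let $\Pi$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$. For every prime $q\neq p$, the decomposition group of $\Pi$ at $q$ is the product of $\Z_p$ and an infinite procyclic group of order prime to $p$. The second factor has infinite image in the quotient of $\Pi$ by its prosolvable radical.
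\end{teo}

\section{Bibliography}

\noindent[AD] Amoroso, F.; Dvornicich, R., {\it A lower bound for the height in abelian extensions}, J. Number Theory {\bf 80} (2000) 260--272.\medskip

\noindent[BRR] Beckwith, O.; Raum, M.; Richter, O., {\it Imaginary quadratic fields with $\ell$-torsion-free class groups and specified split primes}, Int. Math. Res. Not. (2024).\medskip

\noindent[Ca] Carayol, H., {\it Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. {\bf 19} (1986) 409--468.\medskip

\noindent[Ch] Chenevier, G., {\it On number fields with given ramification}, Compositio Math. {\bf 143} (2007) 1359--1373.\medskip

\noindent[CC] Chenevier, G.; Clozel, L., {\it Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. {\bf 22} (2009) 467--519.\medskip

\noindent[De] Demb\'el\'e, L., {\it A non-solvable Galois extension of $\Q$ ramified at $2$ only}, C. R. Math. Acad. Sci. Paris {\bf 347} (2009) 111--116.\medskip

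\noindent[DGV] Demb\'el\'e, L.; Greenberg, M.; Voight, J., {\it Nonsolvable number fields ramified only at $3$ and $5$}, Compositio Math. {\bf 147} (2011) 716--734.\medskip

\noindent[Di] Dieulefait, L., {\it A non-solvable extension of $\Q$ unramified outside $7$}, Compositio Math. {\bf 148} (2012) 669--674.\medskip

\noindent[Ha] Hartung, P., {\it Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory {\bf 6} (1974) 276--278.\medskip

\noindent[Hi] Hijikata, H., {\it Explicit formula of the traces of Hecke operators for $\Gamma_0(N)$}, J. Math. Soc. Japan {\bf 26} (1974) 56--82.\medskip

\noindent[JL] Jacquet, H.; Langlands, R., {\it Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.\medskip

\noindent[Kh] Khare, C., {\it On isomorphisms between deformation rings and Hecke rings}, Invent. Math. {\bf 154} (2003) 199--222.\medskip

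\noindent[Ko] Konyagin, S., {\it Estimates for Gaussian sums and Waring's problem modulo a prime}, Trudy Mat. Inst. Steklov. {\bf 198} (1992) 111--124.\medskip

\noindent[Lo] Loxton, J., {\it On the maximum modulus of cyclotomic integers}, Acta Arith. {\bf 22} (1972) 69--85.\medskip

\noindent[NH] Nakagawa, J.; Horie, K., {\it Elliptic curves with no rational points}, Proc. Amer. Math. Soc. {\bf 104} (1988) 20--24.\medskip

\noindent[Ra] Ramakrishna, R., {\it Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. {\bf 156} (2002) 115--154.\medskip

\noindent[Se1] Serre, J.-P., {\it Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. {\bf 15} (1972) 259--331.\medskip

\noindent[Se2] Serre, J.-P., {\it R\'epartition asymptotique des valeurs propres de l'op\'erateur de Hecke $T_p$}, J. Amer. Math. Soc. {\bf 10} (1997) 75--102.\medskip

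\noindent[Ta] Taylor, R., {\it On icosahedral Artin representations, II}, Amer. J. Math. {\bf 125} (2003) 549--566.\medskip

\noindent[TW] Taylor, R.; Wiles, A., {\it Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. {\bf 141} (1995) 553--572.\medskip

\noindent[TV] Treumann, D.; Venkatesh, A., {\it Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. {\bf 183} (2016) 177--228.\medskip

\noindent[Wa1] Washington, L., {\it The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension}, Invent. Math. {\bf 49} (1978) 87--97.\medskip

\noindent[Wa2] Washington, L., {\it Introduction to cyclotomic fields}, second edition, Graduate Texts in Math. 83, Springer, 1997.\medskip

\noindent[Wi1] Wiles, A., {\it Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. {\bf 141} (1995) 443--551.\medskip

\noindent[Wi2] Wiles, A., {\it On class groups of imaginary quadratic fields}, J. London Math. Soc. {\bf 92} (2015) 411--426.

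\end{document}
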